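# The Spectrum Problem for integral group rings has a negative answer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite simple groups G such that ℤG has a normalized torsion unit whose order is not the order of any element of G. This answers the Spectrum Problem and Kimmerle's Problem negatively. The units have order 4·3^a. We also show that no example has order p^a r with p and r prime, and that normalized units of prime order are always rationally conjugate to group elements.

## 1. Introduction

Let G be a finite group and V(ℤG) the group of units of augmentation 1 in ℤG. The **Spectrum Problem** [S, Problem 8] asks whether the order of every torsion element of V(ℤG) is the order of an element of G.

**Previous results.** The answer is positive for prime power orders (Cohn–Livingstone [CL]), for solvable groups (Hertweck [H1]) and for Frobenius groups (Kimmerle–Konovalov [KK]).

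The case of orders pr, with p ≠ r prime, is the Prime Graph Question. Bächle and Margolis [BM2] settled order 3r when a Sylow 3-subgroup has order 3, and Caicedo and Margolis [CM] extended this to every prime in place of 3. Further families are treated in [BM3, EM3].

Zassenhaus conjectured that every torsion element of V(ℤG) is conjugate in ℚG to an element of G. Eisele and Margolis [EM1] disproved this. Their groups are metabelian, so the Spectrum Problem has a positive answer for them. In [EM2] they proved the conjecture for units of prime order p when a Sylow p-subgroup has order p, and raised the possibility of a counterexample among simple groups. See [MR1] for a survey.

**New results.**

**Theorem A.** *There is an integer a₀ with the following property. Let a ≥ a₀, let d = 2·3^(a−1), and let q ≡ 11 (mod 72) be a prime that is sufficiently large in terms of a. Then G = PSL_d(q) has no element of order 4·3^a, but V(ℤG) has one.*

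Such a unit is not conjugate to an element of G in ℚH for any group H ⊇ G. So Kimmerle's Problem has a negative answer, as does the equivalent General Bovdi Problem ([S, Problem 44]; see [MR2]). The Zassenhaus conjecture also fails for infinitely many simple groups. We do not compute a₀ or the bound on q.

The factor 4 cannot be replaced by 2.

**Theorem B.** *Let G be any finite group and let u ∈ V(ℤG) have finite order n.*

1. *If n is prime, then u is conjugate in ℚG to an element of G.*
2. *For each prime p dividing n, the coefficients of u at the elements whose p-part has the same order as the p-part of u sum to 1.*
3. *If n = p^a r with p ≠ r prime, then G has an element of order n.*

*In particular, the Prime Graph Question has a positive answer for every finite group.*

**Method.** The lattice method of [BM1, BM2] compares the eigenvalues of a unit on p-adic lattices with its Jordan blocks on simple modules in characteristic p. In [BM2, §3] the obstruction comes from the special position of the trivial module. We apply this idea to the regular lattice, in both directions.

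For Theorem B we isolate the summand that carries the trivial module. For Theorem A we arrange that this summand is the same as for a group element. We then show that nothing else obstructs at p, provided almost all Jordan blocks on the other simple modules have maximal size.

A converse to the lattice method for blocks of defect one appears in [EM2]. Our use of summands of permutation lattices, and the passage from local to global, follow ideas of Cliff–Weiss [CW] and [EM1].

**Notation.** We write x_p for the p-part of x, and ε_x(u) for the sum of the coefficients of u on the class of x.

Let U be cyclic of order n and put Γ = G × U. A homomorphism U → (RG)^× makes RG a Γ-module by (x,y)m = ymx⁻¹. Its character is

(x,y) ↦ |C_G(x)| ε_x(y). (1)

Every RΓ-module that is free of rank one over RG arises in this way. Isomorphic modules correspond to conjugate homomorphisms [EM1, §2].

## 2. An existence criterion

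A *symbol* is a pair (W,φ), where W ≤ U and φ: W → G is a homomorphism. For a prime ℓ, the symbols (W,φ) and (W,φ′) are *ℓ-equivalent* if φ and φ′ are G-conjugate on the Sylow ℓ-subgroup of W.

For a formal integer combination β = Σ cᵢ(Wᵢ,φᵢ) and y ∈ U, put

β(y) = Σ_{i: y∈Wᵢ} cᵢ [U:Wᵢ] φᵢ(y) ∈ ℤG,  ‖β‖ = Σ |cᵢ| [U:Wᵢ].

Assume n > 1. Call β *admissible* if:

- for each prime ℓ | n, identifying ℓ-equivalent symbols reduces β to a single symbol (U,φ) with coefficient 1;
- ε₁(β(y)) = 0 for all y ≠ 1.

Then every β(y) has augmentation 1, and β(1) = 1.

**Proposition 1.** *Let G be non-abelian simple, let β be admissible, and put δ = 1/(4n²‖β‖). Assume:*

**(R1)** *For every prime ℓ ∤ n and every non-trivial irreducible ℓ-Brauer character ψ of G, we have Σ_{y≠1} |ψ(β(y))| < ψ(1).*

**(R2)** *For every prime ℓ | n, every non-trivial simple module S for G over the algebraic closure 𝔽 of 𝔽_ℓ, and every i, the restriction of S to φᵢ(Wᵢ) has a free summand of codimension at most δ dim S.*

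*Then V(ℤG) has an element of order n.*

*Proof.* Let Δᵢ = {(φᵢ(w),w) : w ∈ Wᵢ} and θ = Σ cᵢ Ind_{Δᵢ}^Γ 1. Then

θ(x,y) = |C_G(x)| ε_x(β(y)).

In particular θ restricts to the regular character of G. We first show that, for every prime ℓ, θ is afforded by a ℤ_ℓΓ-lattice that is projective over G.

Write Φ_S for the projective indecomposable character belonging to a simple module S. Distinct indecomposable projective ℤ_ℓH-lattices have no common summand after extension of scalars. This gives the following fact.

**(D)** If an integer combination of characters of projective ℤ_ℓH-lattices is a non-negative combination of the Φ_S, then it is the character of a projective ℤ_ℓH-lattice.

**Step 1: ℓ ∤ n.** Each ℤ_ℓ[Γ/Δᵢ] is projective. So θ = Σ Φ_S ⊗ ν_S with virtual characters ν_S of U. If S has Brauer character ψ, then ν_S(y) is the complex conjugate of ψ(β(y)).

For trivial S we get ν_S = 1. For other S, (R1) shows that every linear character of U has positive multiplicity in ν_S. Now (D) applies.

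**Step 2: ℓ | n.** Let Nᵢ = ℤ_ℓ[(G×Wᵢ)/Δᵢ]. Let W̄ᵢ be the quotient of Wᵢ by the Sylow ℓ-subgroup of ker φᵢ. Then Nᵢ is a lattice for G×W̄ᵢ and is free of rank one over G. Decompose it as

Nᵢ = Cᵢ ⊕ Aᵢ ⊕ Bᵢ.

Here Cᵢ is the unique indecomposable summand with non-zero G-fixed points, Bᵢ is projective over G×W̄ᵢ, and Aᵢ has no summand projective over G×W̄ᵢ.

The lattice Cᵢ is a Scott module. It is a summand of the permutation lattice on the cosets of the Sylow ℓ-subgroup of Δᵢ, and is the unique indecomposable summand of that lattice with non-zero (G×Wᵢ)-fixed points. So Cᵢ depends only on the ℓ-equivalence class of the symbol. By admissibility, Σ cᵢ Ind Cᵢ has the character of a single G-projective lattice C. Here and below Ind means induction to Γ.

Let S be a non-trivial simple 𝔽G-module. We claim that Hom_G(Cᵢ⊕Aᵢ, S) has no non-zero projective W̄ᵢ-summand.

Suppose Hom_G(N,S) has such a summand, for an indecomposable summand N of Nᵢ. Then the norm element of W̄ᵢ is non-zero on Hom_G(N, S⊗λ) for some linear character λ. Since N is G-projective, every G-map out of N is a trace from the trivial subgroup. Hence some non-zero (G×W̄ᵢ)-map 𝔽⊗N → S⊗λ factors through a projective module. It lifts to a surjection onto the projective cover of S⊗λ.

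Thus 𝔽⊗N has a projective summand. So does N/ℓN, and such a summand lifts to a summand of N. Therefore N is projective. Its restriction to G involves only the projective covers of Galois conjugates of S, so N has no G-fixed points. This proves the claim.

Now Hom_G(Nᵢ,S) is S with Wᵢ acting through φᵢ. A free φᵢ(Wᵢ)-module is projective over W̄ᵢ. By the claim and the Krull–Schmidt theorem, the free summand in (R2) occurs in Hom_G(Bᵢ,S). Two estimates follow:

- dim Hom_G(Aᵢ,S) ≤ δ dim S.
- Write the character of Bᵢ as Σ_{S≠1} Φ_S ⊗ ν_{i,S}. Then ν_{i,S}(w) is within 2δ dim S of dim S if φᵢ(w) = 1, and within 2δ dim S of 0 otherwise.

Let Pᵢ be the projective cover of Ind Aᵢ over ℤ_ℓΓ, with kernel Ωᵢ. Since Aᵢ is G-projective without G-fixed points, Pᵢ has no G-trivial quotient. Counting simple quotients gives

dim Hom_G(Pᵢ,S) ≤ n dim Hom_G(Ind Aᵢ,S) ≤ n[U:Wᵢ] δ dim S.

Form the G-projective lattice

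M′ = C ⊕ ⨁_{cᵢ>0} (Ind Aᵢ)^{cᵢ} ⊕ ⨁_{cᵢ<0} Ωᵢ^{|cᵢ|}.

Writing χ(·) for the character of a lattice, we have

θ − χ(M′) = Σ cᵢ χ(Ind Bᵢ) − Σ_{cᵢ<0} |cᵢ| χ(Pᵢ) = Σ_{S≠1} Φ_S ⊗ ν_S (2)

for virtual characters ν_S of U. The estimates give

|ν_S(y) − ε₁(β(y)) dim S| ≤ (n+2)‖β‖ δ dim S < (dim S)/n.

Since ε₁(β(y)) is 1 for y = 1 and 0 otherwise, every ν_S is a genuine character.

Each Ind Bᵢ and each Pᵢ is a sum of lattices Q ⊗ ℤ_ℓ[U_ℓ/K], with Q projective over G×U_{ℓ′} and K ≤ U_ℓ. So (2) equals Σ Ψⱼ ⊗ ρⱼ. Here the ρⱼ are the characters of the irreducible U_ℓ-lattices ℤ_ℓ[ζ], for ℓ-power roots of unity ζ, and each Ψⱼ is an integer combination of characters of projective ℤ_ℓ[G×U_{ℓ′}]-lattices.

As the ν_S are characters, (D) applies to each Ψⱼ. Hence (2) is afforded by a G-projective lattice. Its direct sum with M′ affords θ.

**Step 3: globalization.** Step 1 for a prime ℓ ∤ n|G| shows that θ is a character. It is a difference of characters of ℚΓ-modules, so it is afforded by a ℚΓ-module. This gives u₀ ∈ ℚG with u₀ⁿ = 1. By (1), u₀ has augmentation 1 and order exactly n.

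Projective ℤ_ℓG-lattices are determined by their characters, so the lattices of Steps 1 and 2 are free of rank one over G. Hence there are γ_ℓ ∈ (ℚ_ℓG)^× with γ_ℓ u₀ γ_ℓ⁻¹ ∈ ℤ_ℓG. For almost all ℓ we take γ_ℓ = 1.

Put e = (1 + u₀ + … + u₀^(n−1))/n. By Step 1, χ(e) > 0 for every irreducible character χ of G. Reduced norms are surjective over ℓ-adic fields. So the elements v + (1−e), with v ∈ (eℚ_ℓGe)^×, have every possible reduced norm. They commute with u₀. We may therefore assume that each γ_ℓ has reduced norm 1.

The group G has no irreducible character of degree 2, so ℚG has no quaternion component. Strong approximation [PR, Theorem 7.12] says that the norm-one group of ℚG is then dense in its group of finite adelic points. So there is b ∈ (ℚG)^× with γ_ℓ b⁻¹ ∈ (ℤ_ℓG)^× for all ℓ. Then bu₀b⁻¹ lies in every ℤ_ℓG, and hence in ℤG. ∎

## 3. The groups and the combination β

In Sections 3–6 let a ≥ 4, d = 2·3^(a−1) and n = 4·3^a = 6d. Let q ≡ 11 (mod 72) be prime and G = PSL_d(q) = SL_d(q)/{±1}. Since q ≡ 2 (mod 9), q has order d modulo 3^a. Also q ≡ 3 (mod 8).

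**Lemma 2.** *G has no element of order n.*

*Proof.* An element of order 3^a in SL_d(q) is irreducible. Its centralizer is therefore cyclic of order (q^d−1)/(q−1). The 2-part of this number is 4, and the centralizer contains −1. ∎

### Elements

We use the same letter for a matrix and its image in G.

Identify 𝔽_q^d with the field of order q^d. Let g be multiplication by a primitive 3^a-th root of unity and ι multiplication by √−1. Put Q = q^(d/2). Since Q ≡ −1 (mod n), both lie in SL₂(Q) ≤ SL_d(q).

For 2 ≤ r ≤ a−2, write 𝔽_q^d as a tensor product of spaces of dimensions 3^(a−r) and D_r = 2·3^(r−1). Let R_r be the cyclic shift of a basis of the first factor. It has order 3^(a−r).

Fix J₀ ∈ SL₂(q) with J₀² = −1. Using r = 2, put

R = R₂, J = 1 ⊗ diag(J₀,J₀,J₀), h = 1 ⊗ diag(1,1,−1,−1,J₀).

The matrices ι and J are conjugate in GL_d(q). Their centralizers have surjective determinant, so they are conjugate in SL_d(q).

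For semisimple x ∈ G, lift the eigenvalues of a preimage to complex roots of unity, as in the definition of Brauer characters. This gives a matrix in SL_d(ℂ), up to sign and conjugacy. We apply the following terms to x through this matrix.

For x ∈ SL_d(ℂ) of finite order put τ(x) = tr(x)/d. Call x:

- *balanced* if its multiset of eigenvalues is invariant under multiplication by cube roots of unity;
- *tame* if x¹² = 1, τ(x) is real, and no eigenvalue has multiplicity greater than 19d/20.

The identity is neither balanced nor tame.

If R_r^i ≠ 1, then R_r^i(1⊗w) is balanced for every semisimple w. If g^i has order 3^b ≥ 9, then g^i and g^iι are balanced. Indeed, their spectra are stable under raising to the power q^(2·3^(b−2)), and this multiplies each eigenvalue by a primitive cube root of unity.

### The basic combination

Write U = ⟨s⟩×⟨t⟩, with s of order 3^a and t of order 4. For I = 3^r or 2·3^r, the subgroup W of index I is generated by s^(3^r) together with t or t², respectively. Let [x,w]_I be the symbol sending these two generators to x and w. Define

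β₀ = [R,h]₁ + [g,ι]₁ − [R,J]₁
  − 4( [g,ι]₂ − [g,1]₂ − [R,J]₂ + [R,1]₂ )
  + ( [R,h]₉ − [R,J]₉ − [R⁹,h]₉ + [R⁹,J]₉ ).

Under 3-equivalence β₀ reduces to [g,ι]₁. Under 2-equivalence it reduces to [R,h]₁.

For any combination β, let β°(y) be β(y) with its balanced terms deleted. Substitution gives the following table, in which z is an element of order 3 in ⟨g⟩.

| order of y | β₀°(y) |
|---|---|
| 2 | h² |
| 4 | h^(±1) |
| 3 | z |
| 6 | 9z − 8zι + 8J − 8h² |
| 12 | zι + 8J − 8h^(±1) |
| 18 | 8J − 8h² |
| 36 | 8J − 8h^(±1) |
| 9, or a multiple of 27 | 0 |

To check the table, note that s ↦ R and s⁹ ↦ R⁹ have kernels of order 9, while s ↦ g and s⁹ ↦ R are faithful. For example, at order 6 the three lines of β₀ contribute

h² + z − 1,  −8(zι − z − J + 1),  9(1 − h²).

So β₀ is admissible. All elements in the table are tame, and

τ(h^(±1)) = τ(J) = 0, |τ(h²)| = 1/3, |τ(z)| = 1/2, |τ(zι)| = √3/2.

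### Correction terms

If β°(y) = Σ b_x x, put P_m(y) = Σ b_x τ(x)^(2m).

**Lemma 3.** *For all large a there is an admissible β, with ‖β‖ independent of a and q, such that:*

1. *for y ≠ 1, β°(y) is a combination of tame elements, and it is zero unless y³⁶ = 1;*
2. *Σ_{y≠1} |P_m(y)| ≤ 2/3 for every m ≥ 1;*
3. *the image of each symbol lies in ⟨g,ι⟩ or has reducible preimage in SL_d(q).*

*Proof.* Let k be a large integer and a ≥ k+2. In the tensor decomposition for R_k, let wᵢ = 1 ⊗ diag(−1,…,−1,1,…,1), with 2i entries −1. Then τ(wᵢ) = 1 − iη, where η = 6/3^k. We use only those i with |1 − iη| ≤ 9/10, so wᵢ is tame.

For e, I ∈ {1,2} and integers cᵢ with Σ cᵢ = 0, consider

T = (2/I) Σ cᵢ ( [R_k^(3^e), wᵢ]_{3^k I} − [R_k^(3^(e−1)), wᵢ]_{3^k I} ).

It vanishes under both 2-equivalence and 3-equivalence. If the 3-part of y has order less than 3^e, the terms of T(y) cancel. If it has order greater than 3^e, they are all balanced. In the remaining case we use Σ cᵢ = 0. The result is

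T°(y) = (12/η) Σ cᵢwᵢ if y has order 3^e·4/I, and T°(y) = 0 otherwise.

We can therefore modify β₀° independently at the orders 6, 12 and 18, and the result remains admissible.

We claim that for 0 ≤ b ≤ √3/2 the cᵢ can be chosen so that

(12/η) Σ cᵢ (1−iη)^(2m) = b^(2m) + O(η), uniformly in m ≥ 1. (3)

Put f(x) = x^(2m). On [−9/10, 9/10], the derivatives f″ and f‴ are bounded independently of m. Hence

(12/η)( f(x+η) − 2f(x) + f(x−η) ) = 12η f″(x) + O(η²).

Also f(b) = ∫₀^b f″(x)(b−x) dx.

Cut [0,b] into intervals of measure 12η for the measure (b−x)dx, and one remainder of smaller measure. For each of the O(1/η) full intervals, choose a point 1−iη within distance η of it. Add up the second differences at these points.

An interval of length L contributes an error O(η(L+η)), and the remainder contributes O(η). This proves (3), with coefficients of sum zero.

Apply (3) with b = 1/3, 1/2 and √3/2 to cancel the corresponding terms of the table. For a fixed large k we obtain |P_m(y)| ≤ 1/216 for all m and all twelve elements y of order 6, 12 or 18. Then

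Σ_{y≠1} |P_m(y)| ≤ 1/9 + 2·(1/4) + 12/216 = 2/3.

Neither k nor the coefficients depend on a or q. Finally, a symbol built from R_r stabilizes the fixed space of R_r, which is proper and non-zero. This gives part 3. ∎

We fix this β. It remains to verify (R1) and (R2).

## 4. Characteristic different from q

**Lemma 4.** *Let S be a non-trivial simple G-module over an algebraically closed field of characteristic ℓ ≠ q. Let X be the image of a symbol of β. Then the restriction of S to X has a free summand of codimension O(dim S/q). The implied constant depends only on a.*

*Proof.* Call a quantity *small* if it is O(dim S/q). View S as a module for SL_d(q).

*Transvections have small fixed spaces.* Let X_{ij} be the root subgroups. Those in a given row generate an elementary abelian group E of order q^(d−1). Its normalizer is transitive on the non-trivial characters of E. So S^E has codimension at most (dim S)/q in the fixed space of each X_{ij} in that row.

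The same holds for columns. Any two off-diagonal positions are connected through rows and columns. Hence the intersection of the fixed spaces of all X_{ij} has small codimension in each of them. That intersection is S^G = 0.

*If v ≠ 1 and (v−1)² = 0, then v has a small fixed space.* Write v = v₁v₂, where v₁ is a transvection on a two-dimensional summand and v₂ acts on a complement. Then v is conjugate to v₁^c v₂ for each non-zero square c modulo q. On a joint eigenspace of v₁ and v₂ where v₁ is non-trivial, at most one of these elements acts trivially. So

dim S^v ≤ dim S^(v₁) + 2 dim S/(q−1).

*The reducible case.* Suppose the preimage of X is reducible. By Maschke's theorem it preserves a proper decomposition V₁ ⊕ V₂. Then X acts faithfully on the elementary abelian group E = 1 + Hom(V₂,V₁), and it permutes the E-eigenspaces of S.

For each x ≠ 1 in X choose a non-trivial commutator v_x ∈ [x,E]. A character of E fixed by x is trivial on v_x. So the eigenspaces with non-trivial stabilizer have small total dimension. The other eigenspaces form a free X-summand.

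*The case X ≤ ⟨g,ι⟩.* Subgroups of X of prime order have reducible preimage. A non-free Jordan block for the Sylow ℓ-subgroup of X remains non-free on the subgroup of order ℓ. By the previous case, the restriction of S to X is therefore the sum of a projective module and a module of small dimension.

It now suffices to show that the Brauer character ψ of S is small at every ℓ-regular x ≠ 1 in X. For then every indecomposable projective X-module has multiplicity dim S/|X|, up to a small error.

Restrict S to SL₂(Q). Every non-trivial irreducible ℓ-Brauer character of this group has degree at least (Q−1)/2. It is the reduction of an ordinary irreducible character, possibly minus the trivial character [Bo, Chapter 9]. So its values on non-central semisimple elements have modulus at most 3.

The number of trivial composition factors is at most dim S^v, for a unipotent v ≠ 1 in SL₂(Q). Thus |ψ(x)| ≤ dim S^v + 6 dim S/(Q−1), which is small. ∎

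For y ≠ 1 the identity does not occur in β(y). So for fixed a and large q, Lemma 4 gives (R2), and it gives (R1) for every ℓ ≠ q.

## 5. Characters of SL_d(ℂ)

**Lemma 5.** *Let χ be a non-trivial irreducible rational character of SL_d(ℂ)/{±1}.*

**(a)** *If x is balanced, then |χ(x)|/χ(1) = O(d⁻²), with an absolute constant.*

**(b)** *Let ε > 0 and let d be large in terms of ε. There is m ∈ {1,2,…,∞}, depending on χ, such that |χ(x)/χ(1) − τ(x)^(2m)| ≤ ε for all tame x. Here τ(x)^∞ = 0.*

*Proof.* Weights are vectors in ℤ^d modulo constant vectors. Let λ be the highest weight and mult(μ) the multiplicity of μ. The *mass* of a set of weights is its total multiplicity divided by χ(1).

The *support size* of a weight is the least number of non-zero entries in a representative. If it is less than d/2, that representative is unique.

A vector has *type* (i,j) if its positive entries sum to i and its negative entries sum to −j. Let ω_{ij} have i entries 1, j entries −1 and all other entries 0. Let M_{ij} be the mass of its S_d-orbit.

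We use two standard facts.

**(W1)** Replacing a pair of entries (c,0), with |c| ≥ 2, by (c − sgn c, sgn c) does not decrease the multiplicity. This is sl₂-theory.

**(W2)** If μ ≠ λ, then mult(μ) ≤ Σ_r mult(μ+α_r), summed over the simple roots. This holds because no non-zero vector of weight μ is killed by all simple root operators.

*First estimate.* For fixed i, j and large d,

M_{ij} = O(M_{i+1,j+1}/d), unless λ has a representative of type (i,j). (4)

Let μ be a decreasing vector of type (i,j). For at most i+j values of r, the vector μ+α_r has the same type and a larger sum of squares. For the other r it has type (i+1,j+1), and then its multiplicity is at most mult(ω_{i+1,j+1}) by (W1).

The sum of squares is at most i²+j². Downward induction on it, using (W2), gives mult(μ) = O(d·mult(ω_{i+1,j+1})). The orbit of ω_{i+1,j+1} is larger than that of ω_{ij} by a factor of order d². This proves (4).

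*Second estimate.* For fixed σ,

the weights of support size at most σ with an entry of modulus at least 2 have mass O(1/d). (5)

Indeed, apply one move (W1) to each such orbit. The support size grows by one, so the orbit grows by a factor of order d. Each new orbit arises from boundedly many old ones.

*Proof of (a).* For the adjoint character, χ(x) = |tr x|² − 1 = −1. Otherwise λ has neither type (0,0) nor type (1,1), and (4) gives M₀₀ = O(d⁻²).

A balanced x is conjugate to a monomial matrix whose permutation consists of d/3 three-cycles. Only weights that are constant on these cycles contribute to χ(x).

A non-zero weight of this kind has a level set of size 3r with 0 < r < d/3. The fraction of its orbit that contributes is at most

binom(d/3, r) / binom(d, 3r) ≤ binom(d/3, r)⁻² ≤ 9/d².

Hence |χ(x)|/χ(1) ≤ M₀₀ + 9/d².

*Proof of (b).* Choose an even σ that is large in terms of ε, and then let d be large.

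Suppose λ has type (i,j) with i+j ≤ σ. The representation occurs in the tensor product of i copies of the natural module and j copies of its dual. So all its weights have support size at most σ. By (4) and (5), M_{ij} = 1 − O(1/d).

Since τ(x) is real, the average of μ(x) over the orbit of ω_{ij} is τ(x)^(i+j) + O(1/d). The number i+j is positive, and it is even because −1 acts trivially. Take m = (i+j)/2.

In the remaining case we show that m = ∞ works. By (4) and (5), the weights of support size at most σ have mass O(1/d).

Take x diagonal. Since x is tame, we can choose at least d/40 disjoint pairs of coordinates, each carrying two different eigenvalues. Restrict to the Levi subgroup with an SL₂ on each chosen pair.

On an irreducible constituent, the modulus of the normalized trace of x is a product of factors

|sin((r+1)ϑ)| / ((r+1)|sin ϑ|),

where r+1 is the dimension of an SL₂-module and exp(2ϑ√−1) is a non-trivial twelfth root of unity. For r ≥ 1 these factors are at most an absolute constant κ < 1.

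Let N(μ) be the number of chosen pairs on which μ is non-constant. A constituent having μ as a weight has at least N(μ) non-trivial factors. Therefore

|χ(x)| ≤ Σ_μ mult(μ) κ^(N(μ)).

Let μ have support size greater than σ. Some union A of its level sets satisfies σ ≤ |A| ≤ d/2. To find A, take a largest level set if its size is at least σ, and otherwise add level sets until the size first reaches σ. Then pass to the complement if necessary.

Permute the coordinates at random and repeat the following σ/2 times. Reveal the position of an unrevealed member of A. If this position lies in a chosen pair, reveal the occupant of the other position too.

For large d, each step finds a new pair with exactly one member of A with conditional probability at least

(1/20 − σ/d)(1/2 − σ/d) ≥ 1/100.

So the average of κ^N over the orbit of μ is at most (1 − (1−κ)/100)^(σ/2). This is less than ε/2 by the choice of σ. Hence |χ(x)|/χ(1) ≤ ε/2 + O(1/d). ∎

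## 6. Characteristic q and the proof of Theorem A

The next lemma is a weak form of Green's hyperplane restriction theorem; see [Gr] for modules. We include the short proof.

**Lemma 6.** *Let M be a finite-dimensional graded module, generated in degree 0, over a polynomial ring in r ≥ 1 variables over an infinite field. For a general linear form f,*

(i+r−1) dim(M/fM)ᵢ ≤ (r−1) dim Mᵢ.

*Proof.* This is clear if i = 0 or r = 1. Otherwise put c = dim(M/fM)ᵢ and take a second general form f′. Then

c = dim(M/f′M)ᵢ ≤ dim(fM/f′fM)ᵢ + dim(M/(f,f′)M)ᵢ.

The module fM is generated in degree 1, and M/fM is a module in r−1 variables. Induction on i+r gives

(i+r−2)c ≤ (r−1)(dim Mᵢ − c) + (r−2)c,

which is the assertion. ∎

We use three standard facts about the simple modules L(λ) of the algebraic group SL_d in characteristic q. Write b = λ₁ − λ_d.

- Since q is prime, the simple modules of SL_d(q) in characteristic q are the L(λ) with λ restricted (Steinberg [St]).
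- For restricted λ, L(λ) is simple for the Lie algebra [J, II.3.15]. So it is generated from a highest weight vector by the negative root operators.
- If b + d − 1 ≤ q, then L(λ) has the same formal character as in characteristic zero [J, II.5.6].

**Lemma 7.** *Let L = L(λ) be a non-trivial simple G-module, with λ restricted and Brauer character ψ. If 1 ≠ x ∈ G and xⁿ = 1, then |ψ(x)| ≤ 9dn ψ(1)/b.*

*Proof.* Represent all weights by vectors with the same coordinate sum as λ. Grade L = L₀ ⊕ … ⊕ L_b by λ₁ − μ₁.

The commuting root operators E₂₁,…,E_{d1} have degree 1 and generate L from L₀. The Levi subgroup SL_{d−1} preserves the grading and is transitive on the non-zero linear combinations of these operators. So Lemma 6 applies to f = E₂₁.

Decompose L into Jordan strings for f consisting of weight vectors. At most (d/i) dim Lᵢ strings begin in degree i > 0. Hence at most 3d dim L/b strings begin in degree at least b/3.

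The same argument for the dual module shows that at most 3d dim L/b strings end in degree at most 2b/3. All other strings have length greater than b/3. So there are at most 9d dim L/b strings in total.

Conjugate x in the algebraic group to a diagonal matrix whose first two entries differ. Its lifted eigenvalues along a string form a geometric progression whose ratio is a non-trivial n-th root of unity. Their sum has modulus at most n. ∎

**Proof of Theorem A.** Recall that ‖β‖ is independent of a and q. Apply Lemma 5 with ε = 1/(216‖β‖). By Lemma 3, every non-trivial irreducible character χ of SL_d(ℂ)/{±1} satisfies

Σ_{y≠1} |χ(β(y))|/χ(1) ≤ 2/3 + 36‖β‖ε + O(n‖β‖/d²) = 5/6 + O(1/d),

where χ is evaluated on the lifted matrices. Choose a₀ so that this is less than 1 for all a ≥ a₀, and fix such an a.

Put b₀ = 9dn²‖β‖ and let q ≥ b₀ + d. Let L(λ) be a non-trivial simple G-module in characteristic q.

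- If b > b₀, Lemma 7 gives the inequality in (R1).
- If b ≤ b₀, the Brauer character is given by a character χ as above, and the inequality holds again.

So (R1) holds for ℓ = q. Section 4 gives the remaining hypotheses of Proposition 1 once q is large. Therefore V(ℤG) has an element of order n, while G has none by Lemma 2. ∎

## 7. Proof of Theorem B

Now G is any finite group and U = ⟨u⟩ has order n. We use these known facts about a torsion unit v ∈ V(ℤG).

- If v ≠ 1, then ε₁(v) = 0 (Berman–Higman; see [S]).
- ε_x(v) = 0 unless the order of x divides the order of v [H2, Theorem 2.3].
- If ε_x(v^i) ≥ 0 for all x and i, then v is conjugate in ℚG to an element of G [MRSW, Theorem 2.5].

Fix a prime p | n and put z = u^(n/p). For x ∈ G with x^p = 1, let C_x = ⟨(x,z)⟩ ≤ Γ. The next lemma is modelled on Carlson's theorem that the variety of an indecomposable module is connected [Ca].

**Lemma 8.** *Let N be an indecomposable ℤ_pΓ-lattice that is projective over G. If N is non-projective over both C_x and C_{x′}, then x and x′ are conjugate in G.*

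*Proof.* Let E be the ring of ℤ_p-linear endomorphisms of N, and consider the Tate cohomology ring Ĥ\*(Γ,E). Its degree-zero part is a non-zero quotient of the local ring End_Γ(N), so it is local.

Let ξ ∈ H²(Γ,ℤ) be inflated from the class of the periodicity sequence

0 → ℤ → ℤU → ℤU → ℤ → 0.

After tensoring with E, the middle terms become projective over Γ, because N is projective over G. So ξ is invertible in Ĥ\*(Γ,E).

The class ξ is the first Chern class of a faithful linear character λ of U. Let ρ be a complex representation of G. For 0 ≤ j < p, let mⱼ(x) be the multiplicity of λ(z)^j as an eigenvalue of ρ(x). The Chern class cᵢ(ρ) restricts on C_x to aᵢ(x)ξ^i, where

Σᵢ aᵢ(x) T^i = Πⱼ (1+jT)^(mⱼ(x)).

Thus the element cᵢ(ρ)ξ^(−i) − aᵢ(x) of Ĥ⁰(Γ,E) restricts to zero in the non-zero ring Ĥ⁰(C_x,E). So it is not a unit.

The same holds for x′. Since the ring is local, aᵢ(x) ≡ aᵢ(x′) (mod p) for all i. Unique factorization in 𝔽_p[T] gives mⱼ(x) = mⱼ(x′) for j ≠ 0, and comparing dimensions gives it for j = 0. So all characters of G agree on x and x′. ∎

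Let M = ℤ_pG, with character (1). Decompose it into indecomposable Γ-lattices. For each class K of elements x with x^p = 1, let M_K be the sum of the summands that are non-projective over C_x for x ∈ K. By Lemma 8, no summand belongs to two classes.

A lattice for a cyclic group of order divisible by p is projective if it is projective over the subgroup of order p. In that case its character vanishes on generators.

Let y ∈ {u,z} and w ∈ G. The subgroup of order p in ⟨(w,y)⟩ either lies in G or equals some C_x. So the character of M_K at (w,y) equals that of M if this subgroup is C_x with x ∈ K, and it is zero otherwise. For y = u the condition is (w_p)^(n/p) ∈ K. For y = z it is w_p ∈ K.

The group U acts trivially on the rank-one lattice M^G. So the traces of u and z on (M_K)^G both equal its rank. We compute these traces by averaging over G. Writing u(w) for the coefficient of w in u, we obtain, for x ∈ K,

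Σ_{w: (w_p)^(n/p) ∈ K} u(w) = rank (M_K)^G = Σ_{w: w_p ∈ K} z(w) = ε_x(z). (6)

Hence ε_x(z) ≥ 0 for all x. This applies to every unit of order p, and proves part 1.

Summing (6) over all K ≠ {1} proves part 2, since ε₁(z) = 0.

Finally let n = p^a r. The case a = 0 follows from part 1, so let a ≥ 1. Apply part 2 for both p and r. Only classes of order dividing n contribute, so inclusion–exclusion gives

Σ_{w of order n} u(w) = 1 + Σ_{w^(p^(a−1)) = 1} u(w).

The p-th power map is additive modulo p and additive commutators. So the last sum is congruent modulo p to ε₁(u^(p^(a−1))) = 0. The left side is therefore non-zero, and G has an element of order n. ∎
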